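\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\E}{\mathcal E}
\newcommand{\D}{\mathcal D}
\newcommand{\V}{\mathcal V}
\newcommand{\T}{\mathcal T}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Fractional Yamabe flow]{Smooth convergence of the fractional Yamabe flow without a positive mass hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}
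\subjclass[2020]{Primary 35K55; Secondary 35B40, 53C18}

\begin{abstract}
An, Chan and Ho obtained convergence of the fractional Yamabe flow for arbitrary initial energy, conditionally on the fractional positive mass conjecture. We remove this condition. On the conformal infinity of a Poincar\'e--Einstein manifold satisfying the usual spectral assumption, the flow converges in $C^\infty$, at least at a polynomial rate. This holds for all $n\ge2$, all $\gamma\in(0,1)$, all initial metrics, and any sign of the fractional Yamabe constant. The test bubbles are built from harmonic measure. They also yield the positivity of the mass conjectured by Kim, Musso and Wei, when the boundary is locally conformally flat or $n<4+2\gamma$.
\end{abstract}

\maketitle

\section{Introduction}

Hamilton's Yamabe flow deforms a metric on a closed manifold, within its conformal class, towards constant scalar curvature. Its convergence was established by Ye \cite{Ye} for locally conformally flat metrics, by Schwetlick and Struwe \cite{SS} in low dimensions under an energy bound, and by Brendle \cite{Br1,Br2} for arbitrary energy. Brendle's proof relies on the positive mass theorem.

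Graham and Zworski \cite{GZ} used scattering theory to define conformally covariant operators $P^g_\gamma$ of order $2\gamma$ on the conformal infinity of a Poincar\'e--Einstein manifold; see also \cite{CG}. The problem of making $R^g_\gamma:=P_\gamma^g(1)$ constant was posed in \cite{GQ} and studied in \cite{KMW,MN2}, among others. The associated flow was introduced by Jin and Xiong \cite{JX} on the sphere. Daskalopoulos, Sire and V\'azquez \cite{DSV} constructed weak solutions and treated locally conformally flat manifolds of positive Yamabe invariant. For $\gamma=\frac12$, see Almaraz \cite{Al}. Assuming a fractional positive mass conjecture, Chan, Sire and Sun \cite{CSS} obtained convergence below an energy threshold, and An, Chan and Ho \cite{ACH} removed the threshold. Our purpose is to remove the conjecture from the hypotheses.

The mass enters these arguments because the test bubbles are made by gluing a Euclidean bubble to the Green's function. We use bubbles that involve no gluing. For each point $q$ of the filling, consider the conformal metric on the boundary whose volume form is $|\Sn|$ times the harmonic measure seen from $q$. We show that \emph{its fractional curvature is pointwise at most that of the round sphere} (Proposition \ref{prop:curv}). These metrics concentrate like standard bubbles as $q$ approaches the boundary. The pointwise inequality controls both their energy and their interactions.

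\medskip

We now fix the setting. Let $n\ge2$ and $\gamma\in(0,1)$. Let $(X^{n+1},g_+)$ be a connected asymptotically hyperbolic manifold with smooth conformal infinity $(M,[g_0])$, and write $g_+=y^{-2}(dy^2+h_y)$ near $M$, with $h_0=g_0$. We call $(X,g_+)$ \emph{admissible} if it is Poincar\'e--Einstein, or if $h_y$ is smooth up to $y=0$ and
\begin{equation}\label{eq:adm}
\Ric_{g_+}\ge-ng_+,\qquad h_y=g_0+O(y^2).
\end{equation}
Poincar\'e--Einstein metrics also satisfy \eqref{eq:adm}. Throughout the paper we assume that the bottom of the spectrum satisfies
\begin{equation}\label{eq:spec}
\lambda_1(-\Delta_{g_+})>\frac{n^2}{4}-\gamma^2 .
\end{equation}
Put $p=\frac{n+2\gamma}{n-2\gamma}$, $P=P_\gamma^{g_0}$ and $d\mu=d\mu_{g_0}$. For $g=u^{\frac4{n-2\gamma}}g_0$ one has
\[
P^g_\gamma f=u^{-p}P(uf),\qquad R:=R^g_\gamma=u^{-p}Pu,\qquad d\mu_g=u^{p+1}d\mu .
\]
The fractional Yamabe constant is $Y_\gamma=\inf_{u\neq0}\int_M uPu\,d\mu\big/\|u\|_{L^{p+1}}^2$. Normalizing $\mu(M)=1$, the \emph{fractional Yamabe flow} starting at $g_0$ is
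\begin{equation}\label{eq:flow}
\partial_tu=(s-R)u,\qquad u(0)\equiv1,
\end{equation}
where $s=s(t)$ is the average of $R$ with respect to $d\mu_g$.

If $Y_\gamma>0$, then $P$ has a positive Green's function $G$. Let $c_{n,\gamma}=\pi^{-n/2}2^{-2\gamma}\Gamma(\frac n2-\gamma)/\Gamma(\gamma)$. The following is the sign assertion of \cite[Conjecture 1.6]{KMW}.

\begin{conjecture}[Positive Mass Conjecture]\label{conj}
Let $(X,g_+)$ be Poincar\'e--Einstein with $Y_\gamma>0$. In the expansion
\[
G(x,x_0)=c_{n,\gamma}\,d(x,x_0)^{2\gamma-n}+A_0+o(1),
\]
the constant $A_0$ is nonnegative, and it vanishes only for hyperbolic space.
\end{conjecture}

The expansion is understood for $n=2$, or for locally conformally flat $M$ with $g_0$ flat near $x_0$. In this setting it was obtained by Mayer and Ndiaye \cite{MN1} for $\gamma\ne\frac12$, without the sign of $A_0$. For $\gamma=\frac12$ the sign is governed by the positive mass theorem of \cite{ABL}. Almaraz, de Lima and Wang \cite{ALW} recently identified $A_0$ with an ADM-type mass, and they record its positivity as open. The convergence result that we improve is the following.

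\begin{theorem*}[Theorem 1.2 in \cite{ACH}]
Let $(X,g_+)$ be Poincar\'e--Einstein and satisfy \eqref{eq:spec}.\footnote{The statement in \cite{ACH} has $n^2/2$ in place of $n^2/4$. We read it as \eqref{eq:spec}, which is the condition used in Section 2 there. Its condition on the mean curvature is automatic for Poincar\'e--Einstein metrics.} If $Y_\gamma>0$ and the Positive Mass Conjecture holds with $A_0>0$, then \eqref{eq:flow} converges.
\end{theorem*}

Our main result needs neither of the last two hypotheses.

\begin{theorem}\label{thm:main}
Let $n\geq 2$ and $\gamma\in(0,1)$, and let $(X^{n+1},g_+)$ be admissible and satisfy \eqref{eq:spec}. For every smooth metric $g_0$ of unit volume in the conformal infinity, \eqref{eq:flow} has a unique smooth positive solution on $M\times[0,\infty)$. There are a smooth function $u_\infty>0$ and a number $\sigma>0$ such that $u_\infty^{4/(n-2\gamma)}g_0$ has constant fractional curvature and
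\[
\|u(t)-u_\infty\|_{C^k(M)}\le C_k(1+t)^{-\sigma}\qquad\text{for all }k\in\mathbb N,\ t\ge0 .
\]
\end{theorem}

The proof does not use the mass. However, the same bubbles determine its sign, and cases (a) and (b) below settle Conjecture \ref{conj}.

\begin{theorem}\label{thm:mass}
Let $(X,g_+)$ be Poincar\'e--Einstein with \eqref{eq:spec} and $Y_\gamma>0$, and let $x_0\in M$. Assume one of the following:
\begin{enumerate}
\item[(a)] $n=2$;
\item[(b)] $g_0$ is flat near $x_0$;
\item[(c)] $3\le n<4+2\gamma$, and the normal coordinates of $g_0$ at $x_0$ are conformal normal coordinates, in the sense of \cite{LP}, to sufficiently high order.
\end{enumerate}
Then
\[
\liminf_{x\to x_0}\Big(G(x,x_0)-c_{n,\gamma}\,d(x,x_0)^{2\gamma-n}\Big)\ge0,
\]
and the inequality is strict unless $(X,g_+)$ is isometric to $\mathbb H^{n+1}$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The bubble estimates in \cite{ACH} come from \cite{MN2}, which concerns $n=2$ or locally conformally flat $M$. Theorem \ref{thm:main} has no such restriction. It also gives the smoothness and the $C^\infty$ convergence that are left as expectations in \cite{CSS,ACH}.
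\item For a Poincar\'e--Einstein manifold whose conformal infinity has nonnegative Yamabe type, \eqref{eq:spec} holds for every $\gamma$ by Lee's theorem \cite{Lee}.
\item The overall scheme, a one-sided \L ojasiewicz inequality that remains valid in the presence of bubbles, is Brendle's \cite{Br1}, as adapted in \cite{CSS,ACH}.
\item Test functions built from an interior point of $X$ go back to Dutta--Javaheri \cite{DJ} and Li--Qing--Shi \cite{LQS}. The closest precedent for ours is due to Wang and Zhou \cite{WZ}. They compose the radial hyperbolic solution with the distance function, note that this gives a subsolution in $X$, and deduce an upper bound for $Y_\gamma$. A distributional subsolution inequality on the boundary, for the conformal Laplacian with $n=3$, appears in \cite{MWYZ}. We replace the distance by a function of the Green's function of $X$, in the spirit of Hersch's harmonic transplantation \cite{He}. The gradient bound that this requires is the hyperbolic analogue of Colding's \cite[Theorem 3.1]{Co}.
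\end{enumerate}
\end{remark}

\subsection*{Notations}
Unless indicated otherwise, integrals are over $M$ with respect to $d\mu$. The letters $c,C$ denote positive constants independent of $t$ and $\nu$.

\begin{center}
\begin{tabular}{p{2.4cm}p{12cm}}
$a,\ b$ & $\frac n2-\gamma$ and $\frac n2+\gamma$, so that $p=b/a$ and $p+1=n/a$\\
$N$ & $\frac n{2\gamma}=\frac{p+1}{p-1}>1$\\
$R_*$ & $\Gamma(b)/\Gamma(a)$, the fractional curvature of the round $\Sn$\\
$D$ & The operator $-\Delta_{g_+}-ab$ on $X$\\
$d$ & Distance of $g_0$, truncated at $1$\\
$\la\cdot,\cdot\ra$, $\|\cdot\|$ & The $L^2(M)$ pairing and the $H^\gamma(M)$ norm\\
$(\cdot,\cdot)_\gamma$, $\|\cdot\|_\gamma$ & Inner product and norm of $\dot H^\gamma(\R^n)$\\
$F_\ell(t)$ & $\int|R-s|^\ell\,d\mu_{g(t)}$
\end{tabular}
\end{center}

\section{Preliminaries}

In this section we collect the properties of $P$ and of the flow, and reduce Theorem \ref{thm:main} to Proposition \ref{prop:key}.

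We use the following facts from scattering theory \cite{MM,JS,GZ}. For the logarithmic terms that a Poincar\'e--Einstein metric may have when $n\geq4$ is even, see \cite{CDLS,Mar}. All expansions may be differentiated by $y\partial_y$ and tangentially.

\begin{enumerate}
\item[(S1)] For $f\in C^\infty(M)$ there is a unique solution $\E f$ of $D\E f=0$ with $y^{-a}\E f\to f$ at $M$. The operator $P$ is defined by
\[
\E f=y^af-c_\gamma y^bPf+O(y^{a+2}),\qquad c_\gamma=-2^{-2\gamma}\Gamma(-\gamma)/\Gamma(\gamma)>0 .
\]
\item[(S2)] $P$ is a self-adjoint pseudodifferential operator, and $P-(1-\Delta_{g_0})^\gamma$ has order less than $2\gamma$. In particular $\la f,Pf\ra\ge c\|f\|^2-C\|f\|_{L^2}^2$ and $Y_\gamma>-\infty$.
\item[(S3)] For $\zeta\in\{b,n\}$, the Green's function $H_\zeta$ of $-\Delta_{g_+}-\zeta(n-\zeta)$ is positive and symmetric. It satisfies $H_\zeta(q,\cdot)=y^\zeta\big(k_\zeta(q,\cdot)+O(y^2)\big)$ with $k_\zeta\in C^\infty(X\times M)$. Moreover $\E f(q)=2\gamma\int k_b(q,\cdot)f$.
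\end{enumerate}
By \eqref{eq:adm}, near $M$ we have
\begin{equation}\label{eq:barrier}
\big(-\Delta_{g_+}-\zeta(n-\zeta)\big)(y^\zeta+y^{\zeta+1})=(n-2\zeta-1)y^{\zeta+1}+O(y^{\zeta+2})<0 .
\end{equation}
This operator is coercive by \eqref{eq:spec}. The $H^1$ comparison principle in a collar therefore gives $H_\zeta(q,\cdot)\ge c(q)y^\zeta$ there, so $k_\zeta>0$. In particular $\E1>0$. Dividing by $\E1$ gives a maximum principle: if $D\psi\ge0$ weakly in $\Omega\subset X$ and $\liminf\psi/\E1\ge0$ on the boundary of $\Omega$ in $\overline X$, then $\psi\ge0$.

The next lemma is a form of the maximum principles in \cite{GQ}.

\begin{lem}\label{lem:P}
(i) If $0\le f\in C^\infty(M)$ and $f(x_0)=0$, then $Pf(x_0)\le-c\int f$. Consequently, at a minimum point $x_0$ of a smooth function $u\ge0$,
\begin{equation}\label{eq:harnack}
c\int u\le Cu(x_0)-Pu(x_0).
\end{equation}
(ii) There is a symmetric kernel $0\le j\le Cd^{-n-2\gamma}$ such that, for $g=u^{4/(n-2\gamma)}g_0$,
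\begin{align*}
\D_g(f,h)&:=\int f\,(P^g_\gamma-R)h\,d\mu_g\\
&=\frac12\iint\big(f(x)-f(x')\big)\big(h(x)-h(x')\big)u(x)u(x')j(x,x')\,d\mu\,d\mu .
\end{align*}
(iii) The lowest eigenvalue $\lambda_P$ of $P$ has a smooth positive eigenfunction $\phi_1$, and $\lambda_P>0$ if and only if $Y_\gamma>0$. In that case $\la f,Pf\ra\ge c\|f\|^2$ and $c\le G\le Cd^{2\gamma-n}$.
\end{lem}

\begin{proof}
(i) Fix a small $y_1$. Since $k_b>0$, we have $\E f\ge c\int f$ on $\{y=y_1\}$. By \eqref{eq:barrier} and the maximum principle, $\E f\ge c(y^b+y^{b+1})\int f$ for $y<y_1$. Compare this with (S1) at $x_0$, noting that $b<a+2$. For \eqref{eq:harnack}, take $f=u-u(x_0)$.

(ii) Let $-j$ be the Schwartz kernel of $P$ off the diagonal. Its bounds follow from (S2) and (i). The double commutator $[[P^g_\gamma,f],h]$ has order $2\gamma-2<0$, so it is given by integration against its off-diagonal kernel. Apply it to $1$ and integrate against $d\mu_g$. By self-adjointness the result is $-2\D_g(f,h)$, which gives the formula.

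(iii) By (ii), $\la|f|,P|f|\ra\le\la f,Pf\ra$. So there is a nonnegative first eigenfunction. It is smooth by ellipticity and positive by (i). The statements on $Y_\gamma$, coercivity and the upper bound for $G$ follow from (S2) and the Sobolev inequality.

Let $\lambda_P>0$ and let $Pu=f\ge0$ be smooth. Applying (i) to $u-\phi_1\min(u/\phi_1)$ shows that $u\ge0$. Then \eqref{eq:harnack} gives $\int f=\int uP1\le C\int u\le C\min u$. Hence $G\ge c$.
\end{proof}

We abbreviate $\D_g(f)=\D_g(f,f)$. The integral estimates in the next lemma follow \cite{SS,Br1,CSS}.

\begin{lem}\label{lem:flow}
Let $u$ be a smooth positive solution of \eqref{eq:flow} on $[0,T)$. Then $\mu_g(M)=1$ and $s'=-2F_2$. The following hold with constants independent of $T$.
\begin{enumerate}
\item[(i)] There is $L\ge1$ with $Z:=R+L\ge1$. Also $\partial_tu\le Cu$ and $\min u\ge c\int u$.
\item[(ii)] $\sup_t\int Z^Nd\mu_g+\int_0^T\D_g(Z^{N/2})\,dt\le C$, and $\int_0^TF_{\ell+1}\,dt\le C_\ell$ for $1<\ell<N$.
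\item[(iii)] If $Y_\gamma\le0$, then $u\le C$.
\end{enumerate}
\end{lem}

\begin{proof}
Differentiation gives
\[
\partial_td\mu_g=-(p+1)(R-s)d\mu_g,\qquad \partial_tR=-(P^g_\gamma-R)R+(p-1)R(R-s).
\]
The first two claims follow, and so $Y_\gamma\le s\le s(0)$.

(i) At a spatial minimum of $R$ we have $(P^g_\gamma-R)R\le0$, by Lemma \ref{lem:P}(i) applied to $u(R-\min R)$. Thus $\min R$ increases whenever it is below $\min\{0,Y_\gamma\}$, and we may take $L=1-\min\{0,Y_\gamma,\min R(0)\}$. Then $\partial_tu\le(s(0)+L)u$. Since $\min u\le1$ and $Pu\ge-Lu^p$, the last claim follows from \eqref{eq:harnack}.

(ii) For $\ell>1$,
\begin{equation}\label{eq:Zl}
\frac d{dt}\int Z^\ell d\mu_g=-\ell\,\D_g(Z^{\ell-1},Z)-(p-1)\int\big[(N-\ell)Z^\ell+\ell LZ^{\ell-1}\big](R-s)\,d\mu_g .
\end{equation}
By Lemma \ref{lem:P}(ii), $\D_g(Z^{\ell-1},Z)\ge\frac{4(\ell-1)}{\ell^2}\D_g(Z^{\ell/2})$. With $\bar Z=s+L$, we have
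\[
\int Z^i(R-s)\,d\mu_g=\int(Z^i-\bar Z^i)(Z-\bar Z)\,d\mu_g .
\]
This is nonnegative for $i>0$, and at least $F_{i+1}$ for $i\ge1$. Now integrate \eqref{eq:Zl} in time, for $\ell=N$ and for $\ell<N$.

(iii) Let $v=u/\phi_1$ attain its maximum at $x^+$ and its minimum at $x^-$. Lemma \ref{lem:P}(i) gives $Pu(x^+)\ge\lambda_Pu(x^+)$ and $Pu(x^-)\le\lambda_Pu(x^-)$. Hence, for almost every $t$,
\[
\frac d{dt}\log\frac{\max v}{\min v}=R(x^-)-R(x^+)\le\lambda_P\big(u(x^-)^{1-p}-u(x^+)^{1-p}\big).
\]
As $\lambda_P\le0$, this is nonpositive whenever $\max v/\min v\ge\max\phi_1/\min\phi_1$. So $\max u/\min u$ stays bounded, while $\min u\le1$.
\end{proof}

The following is proved in Appendix \ref{app:reg}.

\begin{prop}\label{prop:reg}
The flow \eqref{eq:flow} has a unique smooth positive solution on $M\times[0,\infty)$. If $u$ is bounded, then $u(t)$ and $1/u(t)$ are bounded in every $C^k(M)$, uniformly in $t$.
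\end{prop}

Let $s_\infty=\lim_{t\to\infty}s(t)$. The main step is the following inequality.

\begin{prop}\label{prop:key}
Suppose that $t_\nu\to\infty$ and $F_2(t_\nu)\to0$. Then there are $\delta\in(0,1)$ and $C$ such that, along a subsequence,
\[
s(t_\nu)-s_\infty\le CF_2(t_\nu)^{\frac{1+\delta}2}.
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Proposition \ref{prop:key}]
Put $\Theta=s-s_\infty\geq0$. We claim that $\Theta\le F_2^{(1+\delta)/2}$ for some $\delta\in(0,1)$ and all large $t$. Otherwise there are $t_\nu\to\infty$ with $\Theta(t_\nu)>F_2(t_\nu)^{(1+1/\nu)/2}$. This forces $F_2(t_\nu)\to0$ and contradicts Proposition \ref{prop:key}.

If $\Theta$ vanishes at some time, the flow is stationary from then on. Otherwise, for large $t$,
\[
\Theta'\le-2\Theta^{\frac2{1+\delta}},\qquad-\big(\Theta^{\frac\delta{1+\delta}}\big)'\ge cF_2^{1/2}.
\]
In both cases $\int_t^\infty F_2^{1/2}\le Ct^{-\delta/(1-\delta)}$. Since $\|\partial_tu^{(p+1)/2}\|_{L^2}=\frac{p+1}2F_2^{1/2}$, the function $u(t)^{(p+1)/2}$ converges in $L^2$ at this rate. In particular the family $\{u(t)^{p+1}\}$ is equi-integrable.

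Next we show that $u$ is bounded. For $Y_\gamma\le0$ this is Lemma \ref{lem:flow}(iii). For $Y_\gamma>0$, fix $\ell$ with $\max\{2,N\}<\ell<N+1$. By Lemma \ref{lem:flow}(ii), each interval $[i,i+1]$ contains a time $t_i$ with $F_\ell(t_i)\le C$. Lemma \ref{lem:BK} gives $u(t_i)\le C$, and $\partial_tu\le Cu$ extends the bound to all times.

By Proposition \ref{prop:reg}, $u$ is bounded below and bounded in every $C^k$. Interpolating with the $L^2$ convergence gives the asserted estimate with $\sigma=\frac{\delta}{2(1-\delta)}$. Finally, $F_2(t)$ converges and is integrable, so the limit has $R\equiv s_\infty$.
\end{proof}

\section{Blow-up analysis}

Let $t_\nu$ be as in Proposition \ref{prop:key}, and write $u_\nu=u(t_\nu)$. We pass to subsequences without further mention. Define
\[
J(u)=\frac12\la u,Pu\ra-\frac{s_\infty}{p+1}\int|u|^{p+1}.
\]
The sequence $u_\nu$ is bounded in $H^\gamma(M)$, and $J'(u_\nu)=(R-s_\infty)u_\nu^p$. By the Sobolev and H\"older inequalities,
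\begin{equation}\label{eq:eta}
\eta_\nu:=\|J'(u_\nu)\|_{H^{-\gamma}}\le C\big(F_2(t_\nu)^{1/2}+s(t_\nu)-s_\infty\big)\to0 .
\end{equation}
From now on $u_\infty$ denotes the weak limit of $u_\nu$. It solves $Pu_\infty=s_\infty u_\infty^p$.

If $Y_\gamma\le0$, then $u_\nu\to u_\infty>0$ smoothly, by Lemma \ref{lem:flow}(iii) and Proposition \ref{prop:reg}. In this case we set the number $m$ of bubbles equal to $0$, and all statements about bubbles below are void. Whenever bubbles occur we therefore have $s_\infty\ge Y_\gamma>0$.

The standard bubbles are
\[
U_{\xi,\lambda}(x)=\theta\Big(\frac{2\lambda}{\lambda^2+|x-\xi|^2}\Big)^a,\qquad\theta=(R_*/s_\infty)^{\frac1{p-1}},\qquad U=U_{0,1}.
\]
By \cite{CLO}, they are all the nonzero nonnegative solutions of $(-\Delta)^\gamma U=s_\infty U^p$ in $\dot H^\gamma(\R^n)$. Put
\[
\beta=\frac\gamma n\|U\|_\gamma^2=\frac\gamma ns_\infty\int_{\R^n}U^{p+1}dx .
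\]
Let $\T$ be the $(n+2)$-dimensional tangent space at $U$ of the family $\{\alpha U_{\xi,\lambda}\}$. By stereographic projection (see \cite{CFW}), the eigenvalues of $(-\Delta)^\gamma$ with weight $s_\infty U^{p-1}$ are $\frac{\Gamma(i+b)}{R_*\Gamma(i+a)}$, $i=0,1,2,\dots$. The first two are $1$ and $p$, and their eigenspaces span $\T$. Hence
\begin{equation}\label{eq:nondeg}
\|\varphi\|_\gamma^2-ps_\infty\int_{\R^n}U^{p-1}\varphi^2dx>0\qquad\text{for }0\ne\varphi\perp\T .
\end{equation}

A \emph{concentrating sequence} is a sequence $(x_\nu,\varepsilon_\nu)$ with $x_\nu\in M$ and $0<\varepsilon_\nu\to0$, together with isometries $T_{x_\nu}M\cong\R^n$. Two such sequences are \emph{orthogonal} if
\[
\frac{\varepsilon_\nu}{\varepsilon'_\nu}+\frac{\varepsilon'_\nu}{\varepsilon_\nu}+\frac{d(x_\nu,x_\nu')^2}{\varepsilon_\nu\varepsilon_\nu'}\to\infty .
\]
Fix a cut-off $0\le\chi\le1$ on $\R^n$ with small support, equal to $1$ near $0$. Define
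\[
(T_\nu\varphi)(\exp_{x_\nu}x)=\chi(x)\varepsilon_\nu^{-a}\varphi(x/\varepsilon_\nu),\qquad(S_\nu w)(x)=\chi(\varepsilon_\nu x)\varepsilon_\nu^aw(\exp_{x_\nu}\varepsilon_\nu x).
\]
These are uniformly bounded operators between $\dot H^\gamma(\R^n)$ and $H^\gamma(M)$. For fixed $\varphi$ and $w$ we have $T_\nu\varphi\wto0$, $S_\nu w\wto0$ and $S_\nu T_\nu\varphi\to\varphi$. For orthogonal sequences, $S'_\nu T_\nu\varphi\wto0$. Moreover, if $w_\nu$ is bounded and $S_\nu w_\nu\wto\hat w$, then
\begin{equation}\label{eq:rescale}
\la w_\nu,PT_\nu\varphi\ra\to(\hat w,\varphi)_\gamma,\qquad\int(T_\nu U)^{p-1}w_\nu^2\to\int_{\R^n}U^{p-1}\hat w^2dx .
\end{equation}
For the first limit it suffices to take $\varphi\in C_c^\infty$. Then $T_\nu\varphi\to0$ in $H^{\gamma'}$ for $\gamma'<\gamma$, so only the principal symbol of $P$ contributes, and after rescaling it converges to the Euclidean one. The second limit follows from Rellich's theorem on large balls and H\"older's inequality outside them.

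Now take pairwise orthogonal sequences indexed by $k=1,\dots,m$. Suppose $w_\nu\wto w_0$ and $S_{k,\nu}w_\nu\wto\hat w_k$, and put $\rho_\nu=w_\nu-w_0-\sum_kT_{k,\nu}\hat w_k$. Then $\rho_\nu\wto0$ and $S_{k,\nu}\rho_\nu\wto0$, so \eqref{eq:rescale} gives
\begin{equation}\label{eq:bessel}
\la w_\nu,Pw_\nu\ra=\la w_0,Pw_0\ra+\sum_k\|\hat w_k\|_\gamma^2+\la\rho_\nu,P\rho_\nu\ra+o(1).
\end{equation}

The next lemma is the Struwe-type decomposition of \cite{FG,PP}. We recall its proof.

\begin{lem}\label{lem:profile}
The function $u_\infty$ is either zero, or smooth and positive. There are $m\ge0$ pairwise orthogonal concentrating sequences such that $\|u_\nu-u_\infty-\sum_{k=1}^mT_{k,\nu}U\|\to0$. Moreover
\begin{equation}\label{eq:level}
s(t_\nu)-s_\infty=2\big(J(u_\nu)-J(u_\infty)-m\beta\big).
\end{equation}
\end{lem}

\begin{proof}
For the first two claims we may assume $Y_\gamma>0$. Lemma \ref{lem:flow}(i) gives $u_\infty\ge c\int u_\infty$, and $u_\infty$ is bounded by Lemma \ref{lem:BK}. Elliptic bootstrapping proves the first claim.

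Suppose we have found $i\geq0$ orthogonal sequences with $S_{k,\nu}u_\nu\wto U$, and let $\rho_\nu=u_\nu-u_\infty-\sum_{k\le i}T_{k,\nu}U$. Assume that $\rho_\nu\not\to0$ in $L^{p+1}$. The refined Sobolev inequality \cite{Ge}
\[
\|f\|_{L^{p+1}(\R^n)}\le C\|f\|_\gamma^{\frac2{p+1}}\|f\|_{\dot B^{-a}_{\infty,\infty}}^{\frac{p-1}{p+1}},
\]
applied in charts, gives a concentrating sequence with $S_\nu\rho_\nu\wto\varphi\ne0$. It is orthogonal to the previous ones, because $S_{k,\nu}\rho_\nu\wto0$. So $S_\nu u_\nu\wto\varphi\ge0$, and $(-\Delta)^\gamma\varphi=s_\infty\varphi^p$ by \eqref{eq:eta} and \eqref{eq:rescale}. After adjusting centers and scales, $\varphi=U$.

By \eqref{eq:bessel} this process stops at some $i=m$. Then $\rho_\nu\to0$ in $L^{p+1}$, and
\[
\la\rho_\nu,P\rho_\nu\ra=\la\rho_\nu,Pu_\nu\ra+o(1)=s_\infty\int u_\nu^p\rho_\nu+o(1)\to0 .
\]

For either sign of $Y_\gamma$ we now have $s_\infty=\la u_\infty,Pu_\infty\ra+m\|U\|_\gamma^2$, that is, $\frac\gamma ns_\infty=J(u_\infty)+m\beta$. Since $J(u_\nu)=\frac12(s(t_\nu)-s_\infty)+\frac\gamma ns_\infty$, we obtain \eqref{eq:level}.
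\end{proof}

The geometry of $X$ enters through the next proposition, which is proved in Appendix \ref{app:bubbles}. Points of $X$ near $M$ are written as $(x,y)$.

\begin{prop}\label{prop:bubbles}
Let $Y_\gamma>0$. There is a continuous family $\{B_q\}_{q\in X}\subset H^\gamma(M)$ of smooth positive functions with the following properties.
\begin{enumerate}
\item[(i)] $PB_q\le s_\infty B_q^p$ on $M$, and $\frac\gamma ns_\infty\int B_q^{p+1}=\beta$.
\item[(ii)] Given a concentrating sequence, put $q_\nu(\xi,\lambda)=(\exp_{x_\nu}\varepsilon_\nu\xi,\ \lambda\varepsilon_\nu)$. Then
\[
\|B_{q_\nu(\xi,\lambda)}-T_\nu U_{\xi,\lambda}\|\to0,
\]
locally uniformly in $(\xi,\lambda)\in\R^n\times(0,\infty)$.
\end{enumerate}
\end{prop}

We choose the parameters of the bubbles by a degree argument, so that no derivatives in $q$ are needed.

\begin{lem}\label{lem:mod}
Let $\bar u_\nu\to u_\infty$ in $H^\gamma(M)$. There are $\alpha_{k,\nu}\to1$ and $B_{k,\nu}=B_{q_{k,\nu}}$ with $\|B_{k,\nu}-T_{k,\nu}U\|\to0$ such that
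\[
v_\nu=\bar u_\nu+\sum_{k=1}^m\alpha_{k,\nu}B_{k,\nu},\qquad w_\nu=u_\nu-v_\nu
\]
satisfy $\|w_\nu\|\to0$ and, for large $\nu$, $S_{k,\nu}w_\nu\perp\T$ for $1\le k\le m$.
\end{lem}

\begin{proof}
Let $\Pi_\T$ be the orthogonal projection onto $\T$. Consider the continuous maps
\[
(\alpha_k,\xi_k,\lambda_k)_{k}\longmapsto\Big(\Pi_\T S_{k,\nu}\Big(u_\nu-\bar u_\nu-\sum_i\alpha_iB_{q_{i,\nu}(\xi_i,\lambda_i)}\Big)\Big)_{k}\in\T^m .
\]
By Lemma \ref{lem:profile} and Proposition \ref{prop:bubbles}(ii), they converge locally uniformly to the map $(\Pi_\T(U-\alpha_kU_{\xi_k,\lambda_k}))_k$. The limit vanishes at $(1,0,1)_k$ and has invertible differential there. By Brouwer degree, for large $\nu$ the maps have zeros tending to $(1,0,1)_k$. These zeros are the required parameters.
\end{proof}

Let $\V\subset C^\infty(M)$ be the span of the eigenfunctions of $P-ps_\infty u_\infty^{p-1}$ with nonpositive eigenvalue. It is finite dimensional. Let $\Pi$ be the $L^2$ projection onto $\V$, and write $|\cdot|$ for the $L^2$ norm on $\V$.

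\begin{lem}\label{lem:coercive}
For large $\nu$, every $w\in H^\gamma(M)$ with $S_{k,\nu}w\perp\T$ for $1\le k\le m$ satisfies
\[
J''(u_\nu)(w,w)\ge c\|w\|^2-C|\Pi w|^2 .
\]
\end{lem}

\begin{proof}
Otherwise there are such functions $\tilde w_\nu$ with $\|\tilde w_\nu\|=1$, $\Pi\tilde w_\nu\to0$ and $J''(u_\nu)(\tilde w_\nu,\tilde w_\nu)\le o(1)$. Let $\tilde w_\nu\wto w_0$ and $S_{k,\nu}\tilde w_\nu\wto\hat w_k$. Then $\Pi w_0=0$ and $\hat w_k\perp\T$.

By orthogonality, the minimum of any two of the functions $u_\infty,T_{1,\nu}U,\dots,T_{m,\nu}U$ tends to $0$ in $L^{p+1}$. So Lemma \ref{lem:profile} gives $u_\nu^{p-1}-u_\infty^{p-1}-\sum_k(T_{k,\nu}U)^{p-1}\to0$ in $L^N$. By \eqref{eq:rescale} and \eqref{eq:bessel},
\begin{align*}
J''(u_\nu)(\tilde w_\nu,\tilde w_\nu)={}&\la w_0,(P-ps_\infty u_\infty^{p-1})w_0\ra+\la\rho_\nu,P\rho_\nu\ra\\
&+\sum_k\Big(\|\hat w_k\|_\gamma^2-ps_\infty\int_{\R^n}U^{p-1}\hat w_k^2\,dx\Big)+o(1).
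\end{align*}
Since $\rho_\nu\wto0$, (S2) gives $\la\rho_\nu,P\rho_\nu\ra\ge c\|\rho_\nu\|^2-o(1)$. By the definition of $\V$ and \eqref{eq:nondeg}, we conclude that $w_0=0$, $\hat w_k=0$ and $\|\rho_\nu\|\to0$. This contradicts $\|\tilde w_\nu\|=1$.
\end{proof}

\section{The case \texorpdfstring{$u_\infty\equiv0$}{u=0}}

Here $Y_\gamma>0$ and $\V=\{0\}$, and we apply Lemma \ref{lem:mod} with $\bar u_\nu=0$. The next estimate is modelled on Brendle's use of H\"older's inequality for sums of bubbles \cite[Section 5]{Br1}. Because our bubbles are subsolutions, it has no error terms and holds for every configuration.

\begin{prop}\label{prop:zero}
For all $q_1,\dots,q_m\in X$ and $\alpha_1,\dots,\alpha_m\ge0$, the function $v=\sum_k\alpha_kB_{q_k}$ satisfies $J(v)\le m\beta$. In particular $J(v_\nu)\le m\beta$.
\end{prop}

\begin{proof}
By Proposition \ref{prop:bubbles}(i), for any function $W\ge\max_kB_{q_k}$ we have
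\begin{equation}\label{eq:pair}
\la B_{q_i},PB_{q_k}\ra\le s_\infty\int B_{q_i}B_{q_k}W^{p-1}.
\end{equation}
Hence $\la v,Pv\ra\le s_\infty\int v^2W^{p-1}$. Maximizing over $v\ge0$ gives the pointwise inequality
\begin{equation}\label{eq:young}
\frac12v^2W^{p-1}-\frac{v^{p+1}}{p+1}\le\frac\gamma nW^{p+1}.
\end{equation}
With $W=\max_kB_{q_k}$, we obtain $J(v)\le\frac\gamma ns_\infty\sum_k\int B_{q_k}^{p+1}=m\beta$.
\end{proof}

\section{The case \texorpdfstring{$u_\infty>0$}{u>0}}

We begin with the finite dimensional reduction of \cite{Si,Br1}.

\begin{lem}\label{lem:LS}
There is a real analytic map $z\mapsto\bar u_z$, from a neighborhood of $0$ in $\V$ to the positive functions in $C^2(M)$, such that $\bar u_0=u_\infty$ and
\[
\Pi(\bar u_z-u_\infty)=z,\qquad e_z:=P\bar u_z-s_\infty\bar u_z^p\in\V .
\]
For some $\delta\in(0,1)$ and all small $z$, we have $|J(\bar u_z)-J(u_\infty)|\le C|e_z|^{1+\delta}$.
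\end{lem}

\begin{proof}
For large $k$, the map $u\mapsto Pu-s_\infty u^p$ is analytic from a neighborhood of $u_\infty$ in $H^k$ to $H^{k-2\gamma}$. Its differential at $u_\infty$ is an isomorphism between the $L^2$-orthogonal complements of $\V$ in these spaces. The analytic implicit function theorem gives $\bar u_z$.

For $\psi\in\V$ we have $\Pi\partial_\psi\bar u_z=\psi$, and so $\partial_\psi J(\bar u_z)=\la e_z,\psi\ra$. The last claim is therefore \L ojasiewicz's gradient inequality for the analytic function $z\mapsto J(\bar u_z)$.
\end{proof}

Put $z_\nu=\Pi(u_\nu-u_\infty)$, which tends to $0$. Write $\bar u_\nu=\bar u_{z_\nu}$ and $e_\nu=e_{z_\nu}$, so that $c\le\bar u_\nu\le C$ and $e_\nu\to0$ uniformly. Apply Lemma \ref{lem:mod} with this $\bar u_\nu$, and set
\[
\tau_\nu=\sum_{k=1}^m\int B_{k,\nu}^p .
\]
Since $B_{k,\nu}\wto0$, Rellich's theorem gives $\tau_\nu\to0$. By Proposition \ref{prop:bubbles}(i) and Lemma \ref{lem:P}(iii), $0<B_{k,\nu}\le s_\infty P^{-1}(B_{k,\nu}^p)$. The bound on $G$ then gives
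\begin{equation}\label{eq:Bl}
\|B_{k,\nu}\|_{L^\ell}\le C_\ell\,\tau_\nu\qquad\text{for }1\le\ell<\frac n{n-2\gamma}.
\end{equation}
As $\Pi(u_\nu-\bar u_\nu)=0$, it follows that
\begin{equation}\label{eq:Piw}
|\Pi w_\nu|\le C\tau_\nu .
\end{equation}

\begin{lem}\label{lem:e}
We have $|e_\nu|\le C(\eta_\nu+\tau_\nu+\|w_\nu\|^2)$.
\end{lem}

\begin{proof}
Let $\psi\in\V$ with $|\psi|=1$. Put $\varphi=\partial_\psi\bar u_z|_{z=z_\nu}$, which is bounded in $C^2$, and $h=u_\nu-\bar u_\nu$. The function $P\varphi-ps_\infty\bar u_\nu^{p-1}\varphi$ is a derivative of $e_z$. So it lies in $\V$ and is orthogonal to $h$. Therefore
\[
J'(u_\nu)\varphi=\la e_\nu,\psi\ra-s_\infty\int\varphi\,\big(u_\nu^p-\bar u_\nu^p-p\bar u_\nu^{p-1}h\big).
\]
Since $c\le\bar u_\nu\le C$, the expression in parentheses is bounded in absolute value by $CQ(|h|)$, where $Q(t)=t^2$ for $t\le1$ and $Q(t)=t^p$ for $t\ge1$. The function $Q$ is increasing, and
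\[
Q(2t)\le CQ(t),\qquad Q(t)\le\min\{t+t^p,\ t^2+t^{p+1}\}.
\]
As $h=\sum_k\alpha_{k,\nu}B_{k,\nu}+w_\nu$, \eqref{eq:Bl} gives
\[
\int Q(|h|)\le C\sum_k\int\big(B_{k,\nu}+B_{k,\nu}^p\big)+C\int\big(w_\nu^2+|w_\nu|^{p+1}\big)\le C(\tau_\nu+\|w_\nu\|^2).
\]
Taking the supremum over $\psi$ proves the lemma.
\end{proof}

\begin{prop}\label{prop:pos}
For large $\nu$, we have $J(v_\nu)\le J(\bar u_\nu)+m\beta-c\tau_\nu$.
\end{prop}

\begin{proof}
For $m=0$ there is nothing to prove, so let $m\ge1$. Then $s_\infty>0$. We drop the index $\nu$ and put $W=\max\{\bar u,B_1,\dots,B_m\}$. By \eqref{eq:pair} and $P\bar u=s_\infty\bar u^p+e$,
\[
\la v,Pv\ra\le s_\infty\int v^2W^{p-1}+\int\bar ue+2\sum_k\alpha_kI_k,
\]
where
\[
I_k=\int B_ke-s_\infty\int\bar uB_k\big(W^{p-1}-\bar u^{p-1}\big).
\]
Now use \eqref{eq:young}, the bound $W^{p+1}\le\bar u^{p+1}+\sum_kB_k^{p+1}$, and the identity $J(\bar u)=\frac\gamma ns_\infty\int\bar u^{p+1}+\frac12\int\bar ue$. They give
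\[
J(v)\le J(\bar u)+m\beta+\sum_k\alpha_kI_k .
\]
By \eqref{eq:Bl}, $\int B_ke=o(\tau)$. Fix $A$ with $A^{p-1}\ge2\sup_\nu\max\bar u_\nu^{p-1}$, and fix $1<\ell<\frac n{n-2\gamma}$, so that $\ell<p$. Then
\[
\int\bar uB_k\big(W^{p-1}-\bar u^{p-1}\big)\ge c\int_{\{B_k\ge A\}}B_k^p\ge c\int B_k^p-cA^{p-\ell}\int B_k^\ell\ge c\int B_k^p-C\tau^\ell .
\]
Summing over $k$, we get $\sum_k\alpha_kI_k\le-c\tau+o(\tau)$.
\end{proof}

\begin{cor}\label{cor:pos}
For large $\nu$,
\begin{equation}\label{eq:Jv}
J(v_\nu)\le J(u_\infty)+m\beta+C\eta_\nu^{1+\delta}+o(\|w_\nu\|^2)-c\tau_\nu .
\end{equation}
\end{cor}

\begin{proof}
Combine Proposition \ref{prop:pos} with Lemmas \ref{lem:LS} and \ref{lem:e}, and absorb the term $C\tau_\nu^{1+\delta}$.
\end{proof}

\section{Proof of Proposition \ref{prop:key}}

If $u_\infty\equiv0$, set $\tau_\nu=0$ and $\delta=\frac12$. Then \eqref{eq:Piw} is trivial and \eqref{eq:Jv} follows from Proposition \ref{prop:zero}. So both estimates hold in all cases.

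The second derivative $J''$ is uniformly continuous on bounded subsets of $H^\gamma(M)$. Expanding at $u_\nu$ gives
\[
J(v_\nu)=J(u_\nu)-J'(u_\nu)w_\nu+\frac12J''(u_\nu)(w_\nu,w_\nu)+o(\|w_\nu\|^2).
\]
By Lemma \ref{lem:coercive}, \eqref{eq:Piw} and Young's inequality,
\[
J(u_\nu)\le J(v_\nu)+C\eta_\nu^2-c\|w_\nu\|^2+C\tau_\nu^2 .
\]
Insert \eqref{eq:Jv}. For large $\nu$ the terms in $w_\nu$ and $\tau_\nu$ have nonpositive sum, so
\[
J(u_\nu)-J(u_\infty)-m\beta\le C\eta_\nu^{1+\delta}.
\]
By \eqref{eq:level} and \eqref{eq:eta},
\[
s(t_\nu)-s_\infty\le CF_2(t_\nu)^{\frac{1+\delta}2}+C\big(s(t_\nu)-s_\infty\big)^{1+\delta}.
\]
The last term can be absorbed, since $s(t_\nu)\to s_\infty$. \qed

\appendix

\section{Regularity estimates}\label{app:reg}

The first lemma is the argument of Brezis and Kato \cite{BK}.

\begin{lem}\label{lem:BK}
Let $Y_\gamma>0$ and $\ell>N$. Consider a family of functions $0\le u\in H^\gamma(M)$ with $Pu=Ru^p$ and $\int(1+|R|^\ell)u^{p+1}\le C$. If the functions $u^{p+1}$ are equi-integrable, then the family is bounded in $L^\infty$.
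\end{lem}

\begin{proof}
Write $u=P^{-1}(Vu)+P^{-1}f$, where $V=Ru^{p-1}1_{\{u>A\}}$ and $f=Ru^p1_{\{u\le A\}}$. Since $p\ell\ge p+1$, we have $\|f\|_{L^\ell}\le C(A)$, and hence $\|P^{-1}f\|_{L^\infty}\le C(A)$. Also
\[
\int|V|^N=\int_{\{u>A\}}|R|^Nu^{p+1}\le C\Big(\int_{\{u>A\}}u^{p+1}\Big)^{1-N/\ell},
\]
which tends to $0$ uniformly as $A\to\infty$.

Let $p+1\le i<\infty$. The Hardy--Littlewood--Sobolev inequality gives $\|P^{-1}(Vw)\|_{L^i}\le C_i\|V\|_{L^N}\|w\|_{L^i}$. For large $A$, the map $w\mapsto P^{-1}(Vw)$ thus has norm at most $\frac12$ on both $L^{p+1}$ and $L^i$. Hence $\|u\|_{L^i}\le C_i$ for every finite $i$. By H\"older's inequality, $Pu$ is then bounded in $L^{\ell'}$ for $N<\ell'<\ell$, and so $u$ is bounded.
\end{proof}

Let $\Lambda=(1-\Delta_{g_0})^{1/2}$ and $(f,h)_{H^k}=\la\Lambda^kf,\Lambda^kh\ra$.

\begin{lem}\label{lem:energy}
Let $k\ge1$ and $\alpha\in(0,1)$. If $u$ is smooth, $u\ge1/C_0$ and $\|u\|_{C^\alpha}\le C_0$, then
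\[
(u^{1-p}Pu,u)_{H^k}\ge c\|u\|_{H^{k+\gamma}}^2-C,
\]
where $c$ and $C$ depend only on $k,\alpha,C_0$ and the background data.
\end{lem}

\begin{proof}
Decrease $\alpha$ so that $\alpha<\gamma$ and $P-\Lambda^{2\gamma}$ has order at most $2\gamma-\alpha$. Put $\phi=u^{1-p}$, and let $\pi_\phi$ be Bony's paraproduct by $\phi$, defined in charts. We use the standard estimates (see \cite[Chapter 2]{BCD} and \cite[Chapter 3]{Ta})
\begin{align*}
\|\phi f-\pi_\phi f\|_{H^{k-\gamma}}&\le C\|f\|_{B^{\alpha-2\gamma}_{\infty,\infty}}\|\phi\|_{H^{k+\gamma-\alpha}},\\
\|[\Lambda^{k-\gamma},\pi_\phi]f\|_{L^2}&\le C\|\phi\|_{C^\alpha}\|f\|_{H^{k-\gamma-\alpha}},\\
\|\phi f-\pi_\phi f\|_{L^2}&\le C\|\phi\|_{C^\alpha}\|f\|_{H^{-\alpha/2}},
\end{align*}
and Moser's estimate $\|\phi\|_{H^{k+\gamma-\alpha}}\le C(1+\|u\|_{H^{k+\gamma-\alpha}})$. Apply the first two with $f=Pu$, which is bounded in $B^{\alpha-2\gamma}_{\infty,\infty}$, and the third with $f=\Lambda^{k-\gamma}Pu$. This gives
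\[
\|\Lambda^{k-\gamma}(\phi Pu)-\phi\Lambda^{k+\gamma}u\|_{L^2}\le C\big(1+\|u\|_{H^{k+\gamma-\alpha/2}}\big).
\]
Pair with $\Lambda^{k+\gamma}u$, use $\phi\ge c$, and interpolate between $L^2$ and $H^{k+\gamma}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:reg}]
The equation is $\partial_tu=-u^{1-p}Pu+s(u)u$, where $s(u)=\la u,Pu\ra/\int u^{p+1}$. As long as $1/u$, $\|u\|_{C^\alpha}$ and $s(u)$ are bounded, Lemma \ref{lem:energy} and interpolation give
\begin{equation}\label{eq:Hk}
\frac d{dt}\|u\|_{H^k}^2\le-\|u\|_{H^k}^2+C_k\qquad\text{for every }k\geq1 .
\end{equation}

\emph{Local existence.} Consider the Galerkin approximations defined by the spectral projections of $\Lambda$, for a smooth positive initial datum. They satisfy \eqref{eq:Hk} while they remain in a small $C^2$ neighborhood of the datum. Then $\partial_tu$ is bounded in $C^2$, so they remain there for a uniform time. A subsequence converges to a smooth solution.

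\emph{Uniqueness.} The difference $w=u_1-u_2$ of two smooth solutions satisfies $u_1^{p-1}\partial_tw=-Pw+O(|w|+\|w\|_{L^2})$ on compact time intervals. Since $P$ is bounded below, Gr\"onwall's inequality for $\int u_1^{p-1}w^2$ gives $w=0$.

\emph{Higher estimates.} Suppose that $u\le C$ on $[0,T)$, where $T\le\infty$. Then $\int u\ge c$, so $u\ge c$ by Lemma \ref{lem:flow}(i). In the rest of the proof, Lebesgue norms refer to $d\mu_g$. Lemma \ref{lem:P}(ii) and (S2) give
\[
\|f\|_{L^{p+1}}^2\le C\big(\D_g(f)+\|f\|_{L^2}^2\big).
\]
Let $\ell=N(p+1)/2>N$. Taking $f=Z^{N/2}$ and using Lemma \ref{lem:flow}(ii), we get
\begin{equation}\label{eq:serrin}
\int_I\|Z\|_{L^\ell}^N\,dt\le C\qquad\text{for every interval }I\subset[0,T)\text{ of length at most }1 .
\end{equation}
Next take $f=Z^{\ell/2}$. By \eqref{eq:Zl}, $Z\ge1$ and H\"older's inequality,
\[
\frac d{dt}\|f\|_{L^2}^2+c\D_g(f)\le C\int Zf^2d\mu_g\le C\|Z\|_{L^\ell}\|f\|_{L^{p+1}}^{2-2/N}\|f\|_{L^2}^{2/N}.
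\]
Young's inequality yields $\frac d{dt}\log\|Z\|_{L^\ell}\le C(1+\|Z\|_{L^\ell}^N)$. By \eqref{eq:serrin}, every $t$ is preceded, within distance $1$, by a time at which $\|Z\|_{L^\ell}\le C$. Integrating from that time gives $\|Z\|_{L^\ell}\le C$ on $[0,T)$.

Thus $Pu=Ru^p$ is bounded in $L^\ell$ with $\ell>\frac n{2\gamma}$. By ellipticity, $u$ is bounded in $C^\alpha$ for some $\alpha>0$. Now \eqref{eq:Hk} bounds all derivatives of $u$ on $[0,T)$.

If $T<\infty$, the assumed bound on $u$ follows from $\partial_tu\le Cu$, so the solution extends past $T$. The case $T=\infty$ is the last assertion of the proposition.
\end{proof}

\section{Construction of test bubbles}\label{app:bubbles}

In this appendix, $\nabla$ and $\Delta$ refer to $g_+$. For $q\in X$ put
\[
K_q=n|\Sn|\,k_n(q,\cdot)>0 .
\]
This is $|\Sn|$ times the density of harmonic measure. The flux of $H_n(q,\cdot)$ equals one, so
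\begin{equation}\label{eq:vol}
\int K_q=|\Sn| .
\end{equation}
The Green's function of $\mathbb H^{n+1}$ is $\Phi(r)=|\Sn|^{-1}\int_r^\infty\sinh^{-n}t\,dt$, a decreasing bijection of $(0,\infty)$. Define a smooth function $r=r_q$ on $X\setminus\{q\}$ by
\[
H_n(q,\cdot)=\Phi(r).
\]
Since $\Phi''+n\coth r\,\Phi'=0$ and $n|\Sn|\Phi(r)=(2e^{-r})^n(1+O(e^{-2r}))$, we have
\begin{equation}\label{eq:r}
\Delta r=n\coth r\,|\nabla r|^2,\qquad 2e^{-r}=yK_q^{1/n}\big(1+O(y^2)\big).
\end{equation}
Error terms in $y$ may depend on $q$; no uniformity will be needed.

\begin{lem}\label{lem:grad}
We have $|\nabla r|\le1$. In particular $r\le\operatorname{dist}_{g_+}(q,\cdot)$.
\end{lem}

\begin{proof}
Let $w=|\nabla r|^2$. The asymptotics of the Green's function and its gradient at the pole give $r\to0$ and $w\to1$ at $q$; here we use $n+1\ge3$. By \eqref{eq:r}, $w\to1$ at $M$.

If $\sup w>1$, the supremum is therefore attained in $X\setminus\{q\}$. At a maximum point $\nabla^2r(\nabla r,\cdot)=0$, so $|\nabla^2r|^2\ge(\Delta r)^2/n$. Bochner's formula, \eqref{eq:r} and $\Ric\ge-ng_+$ give
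\[
0\ge\frac12\Delta w\ge n\coth^2r\,w^2-\frac{nw^2}{\sinh^2r}-nw=nw(w-1)>0,
\]
which is a contradiction.
\end{proof}

Let $\Psi(r)>0$ be the function $\E1$ on $\mathbb H^{n+1}$ for the round metric, whose geodesic defining function is $2e^{-r}$. It is smooth on $[0,\infty)$ and satisfies
\begin{equation}\label{eq:Psi}
\begin{gathered}
\Psi''+n\coth r\,\Psi'+ab\,\Psi=0,\\
\Psi(r)=(2e^{-r})^a-c_\gamma R_*(2e^{-r})^b+O(e^{-(a+2)r}).
\end{gathered}
\end{equation}

\begin{prop}\label{prop:curv}
For every $q\in X$, the metric $K_q^{2/n}g_0$ has volume $|\Sn|$ and fractional curvature at most $R_*$. That is,
\[
f_q:=R_*K_q^{b/n}-P\big(K_q^{a/n}\big)\ge0 .
\]
Moreover,
\begin{equation}\label{eq:defect}
\int f_q=\frac{ab}{2\gamma c_\gamma}\int_X\E1\cdot\Psi(r_q)\big(1-|\nabla r_q|^2\big)\,d\mu_{g_+}.
\end{equation}
\end{prop}

\begin{proof}
Put $\psi=\E(K_q^{a/n})-\Psi(r)$. By \eqref{eq:r} and \eqref{eq:Psi}, $\Delta\Psi(r)=-ab\,\Psi(r)|\nabla r|^2$. Hence, by Lemma \ref{lem:grad},
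\[
D\psi=ab\,\Psi(r)\big(1-|\nabla r|^2\big)\ge0 .
\]
This holds weakly across $q$, because $\psi$ is locally Lipschitz. In the expansions (S1) and \eqref{eq:Psi}, the terms of order $y^a$ cancel by \eqref{eq:r}, and
\[
\psi=c_\gamma y^bf_q+O(y^{a+2}).
\]
So $\psi/\E1\to0$ at $M$, and the maximum principle gives $\psi\ge0$. Since $b<a+2$, it follows that $f_q\ge0$.

Finally, apply Green's formula to $\E1$ and $\psi$ on $\{y>y_1\}$. As $y_1\to0$, the boundary term tends to $(b-a)c_\gamma\int f_q$. This proves \eqref{eq:defect}.
\end{proof}

\begin{lem}\label{lem:lower}
Let $q=(x',\varepsilon)$, $x\in M$ and $\varrho=d(x,x')$, with $\varepsilon+\varrho$ small. Let $\kappa$ be a unit speed minimizing $g_0$-geodesic from $x'$ to $x$. Suppose that $h_y(\dot\kappa,\dot\kappa)\le1+\eta$ for $0<y\le\varepsilon+2\varrho$, where $0\le\eta\le1$. Then
\[
K_q(x)\ge\Big(\frac{2\varepsilon}{\varepsilon^2+(1+\eta)\varrho^2}\Big)^n .
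\]
\end{lem}

\begin{proof}
Put $\varrho'=\sqrt{1+\eta}\,\varrho$, and consider the rectangle $[0,\varrho']\times(0,\varepsilon+2\varrho]$ in the hyperbolic half-plane. The map $(t,y)\mapsto(\kappa(t/\sqrt{1+\eta}),y)$ from this rectangle to $X$ does not increase lengths. For $y<\varepsilon$, the hyperbolic geodesic from $(0,\varepsilon)$ to $(\varrho',y)$ stays in the rectangle. By Lemma \ref{lem:grad}, $r_q(x,y)$ is at most its length, so
\[
r_q(x,y)\le\log\frac{\varepsilon^2+\varrho'^2}{\varepsilon y}+o(1)\qquad\text{as }y\to0 .
\]
The claim follows from \eqref{eq:r}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bubbles}]
Define
\[
B_q=\theta K_q^{a/n}.
\]
Continuity in $q$ follows from (S3). Part (i) follows from Proposition \ref{prop:curv}, since $R_*\theta^{1-p}=s_\infty$ and $\int_{\R^n}U^{p+1}dx=\theta^{p+1}|\Sn|$.

For (ii), let $(\xi_\nu,\lambda_\nu)\to(\xi,\lambda)$ and $B_\nu=B_{q_\nu(\xi_\nu,\lambda_\nu)}$. It suffices to show that $\|B_\nu-T_\nu U_{\xi,\lambda}\|\to0$ along a subsequence of any subsequence. By (i),
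\begin{equation}\label{eq:Benergy}
\la B_\nu,PB_\nu\ra\le s_\infty\int B_\nu^{p+1}=\|U\|_\gamma^2 .
\end{equation}
So we may assume that $B_\nu\wto B_\infty$ and $S_\nu B_\nu\wto\hat B$. Apply Lemma \ref{lem:lower} at points with $\varrho=O(\varepsilon_\nu)$, where we can take $\eta=O(\varepsilon_\nu^2)$. It gives $\hat B\ge U_{\xi,\lambda}$. On the other hand, Fatou's lemma and \eqref{eq:vol} give $\int_{\R^n}\hat B^{p+1}dx\le\int_{\R^n}U_{\xi,\lambda}^{p+1}dx$. Hence $\hat B=U_{\xi,\lambda}$.

Put $\rho_\nu=B_\nu-B_\infty-T_\nu U_{\xi,\lambda}$. Then \eqref{eq:bessel} and \eqref{eq:Benergy} give $\la B_\infty,PB_\infty\ra+\la\rho_\nu,P\rho_\nu\ra\le o(1)$. So $B_\infty=0$ and $\|\rho_\nu\|\to0$.
\end{proof}

\section{Proof of Theorem \ref{thm:mass}}

Use $g_0$-normal coordinates at $x_0$, and put $\varrho=d(\cdot,x_0)$. Choose $\omega$ with $n-2\gamma<\omega<n$, and with $\omega<4$ in case (c). We claim that, near $x_0$,
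\begin{equation}\label{eq:flat}
h_y(\partial_\varrho,\partial_\varrho)\le1+C(\varrho+y)^\omega,\qquad d\mu=\big(1+O(\varrho^\omega)\big)dx .
\end{equation}
In case (a) this follows from \eqref{eq:adm}. In case (b), the Fefferman--Graham expansion \cite{FeG} gives $h_y=g_0+O(y^n)$ near $x_0$. In case (c) it gives $h_y=g_0-y^2\mathrm{Sch}+O(y^\omega)$, where $\mathrm{Sch}$ is the Schouten tensor of $g_0$. In conformal normal coordinates \cite[Section 5]{LP}, $d\mu=(1+O(\varrho^4))dx$, the scalar curvature is $O(\varrho^2)$, and the Ricci tensor and its symmetrized derivative vanish at $x_0$. So $\mathrm{Sch}(\partial_\varrho,\partial_\varrho)=O(\varrho^2)$, and \eqref{eq:flat} follows.

\emph{Step 1: a lower bound for $G$.} Write $K_\varepsilon,f_\varepsilon,r_\varepsilon$ for the objects attached to $q_\varepsilon=(x_0,\varepsilon)$. By Lemma \ref{lem:lower} and \eqref{eq:flat}, for a small fixed $\varrho_0$ and all small $\varepsilon$,
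\[
K_\varepsilon\ge\underline K_\varepsilon:=\big(1-C(\varepsilon+\varrho)^\omega\big)\Big(\frac{2\varepsilon}{\varepsilon^2+\varrho^2}\Big)^n1_{\{\varrho<\varrho_0\}}\ge0 .
\]
Since $\omega<n$, we have $\int\underline K_\varepsilon\ge|\Sn|-C\varepsilon^\omega$. By \eqref{eq:vol} and $b<n$,
\[
0\le\int\big(K_\varepsilon^{b/n}-\underline K_\varepsilon^{b/n}\big)\le\int(K_\varepsilon-\underline K_\varepsilon)^{b/n}\le C\varepsilon^{\omega b/n}=o(\varepsilon^a).
\]
The last step uses $\omega>2a$ and $b/n>\frac12$. Also $2^{2\gamma}R_*\int_{\R^n}(1+|x|^2)^{-b}dx=c_{n,\gamma}^{-1}$. It follows that
\[
(2\varepsilon)^{-a}R_*K_\varepsilon^{b/n}\,d\mu\wto c_{n,\gamma}^{-1}\delta_{x_0}\qquad\text{as measures.}
\]
By Proposition \ref{prop:curv} and $G\ge c$,
\[
P^{-1}\big(R_*K_\varepsilon^{b/n}\big)=K_\varepsilon^{a/n}+P^{-1}f_\varepsilon\ge\underline K_\varepsilon^{a/n}+c\int f_\varepsilon .
\]
Divide by $(2\varepsilon)^a$ and let $\varepsilon\to0$ in the sense of distributions. For $0<\varrho<\varrho_0$ we obtain
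\[
c_{n,\gamma}^{-1}G(\cdot,x_0)\ge\varrho^{-2a}-C\varrho^{\omega-2a}+c\,\mathfrak m,\qquad\mathfrak m:=\limsup_{\varepsilon\to0}\varepsilon^{-a}\int f_\varepsilon\ge0 .
\]
As $\omega>2a$, this proves the inequality of the theorem, and shows that it is strict if $\mathfrak m>0$.

\emph{Step 2: rigidity.} Suppose that $\mathfrak m=0$. On each compact subset of $X$, Lemma \ref{lem:grad} gives $r_\varepsilon\le\log(1/\varepsilon)+C$, and so $\Psi(r_\varepsilon)\ge c\varepsilon^a$. By \eqref{eq:defect}, $|\nabla r_\varepsilon|\to1$ in $L^1_{\rm loc}(X)$. By symmetry, (S3) and Harnack's inequality, $H_n(q_\varepsilon,\cdot)\to0$ locally uniformly. Hence $r_\varepsilon\to\infty$, and
\[
|\nabla\log H_n(q_\varepsilon,\cdot)|=\frac{|\Phi'(r_\varepsilon)|}{\Phi(r_\varepsilon)}|\nabla r_\varepsilon|\to n\qquad\text{in }L^1_{\rm loc}(X).
\]
Normalize $H_n(q_\varepsilon,\cdot)$ to equal $1$ at a fixed point. A subsequence converges in $C^\infty_{\rm loc}$ to a positive harmonic function $e^{-n\vartheta}$ on $X$. It satisfies $|\nabla\vartheta|=1$, and therefore $\Delta\vartheta=n$.

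Bochner's formula gives $|\nabla^2\vartheta|^2=n=(\Delta\vartheta)^2/n$. Since $\nabla^2\vartheta(\nabla\vartheta,\cdot)=0$, this forces $\nabla^2\vartheta=g_+-d\vartheta^2$. Thus
\[
(X,g_+)=\big(\R\times\Sigma,\ d\vartheta^2+e^{2\vartheta}g_\Sigma\big)
\]
with $\Sigma$ complete and connected. A conformally compact manifold has bounded curvature and positive injectivity radius. Letting $\vartheta\to-\infty$, the first property shows that $\Sigma$ is flat. The second shows that $\Sigma$ is simply connected, since otherwise $X$ would contain arbitrarily short noncontractible loops. So $\Sigma=\R^n$ and $X=\mathbb H^{n+1}$. \qed

\end{document}
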